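# Nonlinear Landau damping has no uniform rate in any Sobolev space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Vlasov–Poisson equation on the torus near the Maxwellian, or near any nonnegative homogeneous Schwartz equilibrium. We prove that the electric field fails to decay uniformly on every Sobolev neighbourhood of the equilibrium, however small the neighbourhood and however high the index. The reason is that plasma echoes can carry smooth small data to a linearly unstable state. We also construct a single smooth small solution whose field decays no faster than $t^{-1-o(1)}$ and whose scattering state lies in no $H^\beta$ with $\beta>0$. Thus the Mouhot–Villani theorem has no Sobolev version, whatever loss of derivatives or decay rate is allowed.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $\sigma=\pm1$. We study

$$
\partial_tf+v\partial_xf+E\partial_vf=0,\qquad \partial_xE=\sigma(\rho-\bar\rho),\qquad \int_{\mathbb T}E\,dx=0, \tag{VP}
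$$

on $\mathbb T\times\mathbb R$, where $\rho=\int f\,dv$ and $\bar\rho$ is its mean. The *profile* of a solution is $g(t,x,v)=f(t,x+tv,v)$. A subscript $k$ denotes the $k$th Fourier coefficient in $x$, and $\hat g(k,\xi)=\int g_k(v)e^{-i\xi v}dv$.

A homogeneous state $m(v)$ is *linearly unstable* if its Penrose function

$$
D_m(k,z)=1+\sigma\int_0^\infty t\,\hat m(kt)e^{-zt}\,dt
$$

vanishes for some $k\neq0$ and $\operatorname{Re}z>0$.

### Previous results

Near a Penrose-stable equilibrium, Mouhot and Villani [MV] proved nonlinear Landau damping for small analytic perturbations. The field decays at a rate that is uniform in the data, and the profile converges in a slightly weaker norm. This was extended to Gevrey classes of order below 3 in [BMM, GNR1], and to order 3 in [IPWW].

For Sobolev data the question is described in [GNR2] as "largely open". The following negative results are known.

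* Lin and Zeng [LZ] found undamped BGK waves arbitrarily close to equilibrium in $H^s$ for $s<3/2$.
* Bedrossian [B] constructed finite echo chains near small backgrounds. For $s\gg R$, data small in $H^s$ can have $\|E(t_*)\|\gtrsim t_*^{R-s}$ at one large time. Zillinger [Z] studied echo chains in a linearized problem.
* Luo [L] constructed a solution with infinitely many echo cascades near a fixed stable equilibrium. Its data are at the Gevrey-3 threshold. Its profile diverges in $H^{1000}$ and converges in $H^{18}$.
* Zhao and Zi [ZZ] proved norm inflation from $H^s$ to $H^{s-4}$ for the weakly collisional equation.

These results leave open a Sobolev damping theorem with loss of derivatives. Such a theorem would say that data small in a sufficiently high $H^s$ damp at some uniform rate and scatter in some lower $H^\beta$. We show that both conclusions are false.

### New results

Let $\mu(v)\ge0$ be any Schwartz function with $\int\mu=1$. Fix an integer $N\ge2$ and set

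$$
\|h\|_s=\max_{j+d\le s}\ \sup_{x,v}\ \langle v\rangle^N|\partial_x^j\partial_v^dh|.
$$

Fix $s\in\mathbb N$ and $\epsilon>0$. Let $\mathcal B$ be the set of smooth positive data $f_{\rm in}$, with all norms $\|f_{\rm in}\|_j$ finite, such that

$$
\iint(f_{\rm in}-\mu)=0,\qquad \|f_{\rm in}-\mu\|_s<\epsilon .
$$

Since $N$, $s$ and $\epsilon$ are arbitrary, every polynomially weighted Sobolev neighbourhood of $\mu$ contains such a set.

**Theorem 1 (no uniform damping).** *There are $f_*\in\mathcal B$ and $c>0$ with the following properties.*

*(a) The solution with datum $f_*$ has $E(t)=0$ for all large $t$, and its final spatial average is linearly unstable.*

*(b) For every $s'\in\mathbb N$ and $\epsilon'>0$,*

$$
\liminf_{t\to\infty}\ \sup\big\{\|E(t)\|_{L^2}: f_{\rm in}\in\mathcal B,\ \|f_{\rm in}-f_*\|_{s'}<\epsilon'\big\}\ge c .
$$

*In particular, there is no function $\omega(t)\to0$ such that $\|E(t)\|_{L^2}\le\omega(t)$ for all data in $\mathcal B$.*

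**Theorem 2 (slow decay and total loss of regularity).** *There is $f_{\rm in}\in\mathcal B$ whose solution has the following properties.*

*(a) $t\|E(t)\|_{L^\infty}\to0$, but $\limsup_{t\to\infty}t^{1+\beta}\|E(t)\|_{L^2}=\infty$ for every $\beta>0$.*

*(b) $g(t)$ converges in $L^2\cap L^\infty$ to a limit $g_\infty$. For every $\beta>0$, the spatial average of $g_\infty$ is not in $H^\beta(\mathbb R)$, and $\|g(t)\|_{H^\beta}\to\infty$.*

Both theorems hold for either sign $\sigma$. Multiplying by a Maxwellian in the remaining velocities gives the same examples near the Maxwellian on $\mathbb T^d\times\mathbb R^d$.

We do not construct a single solution whose field fails to tend to zero. Our data are $C^\infty$, and, unlike [L], we make no Gevrey claim.

### Method

The iteration over layers in §6 follows the work of Bianchini, Córdoba and Martínez-Zoroa [BCM] on the porous media equation. They cancel a stabilizing background gradient on a small scale, which creates a *hole*. They then add infinitely many layers. Each layer is placed in the hole left by the previous ones, is amplified by them, and leaves a new hole.

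Here there is a loosely analogous hole in time: the field vanishes identically for $t\ge T$. In this hole we place a layer of echoes that leaves a new hole behind it. The layer also overturns the stabilizing gradient $\mu'$ on a fine scale. In a high Sobolev space this cannot be built into the data, so the dynamics has to produce it.

The new ingredient is the construction of a layer. We prescribe the electric field first, as Bernstein, Greene and Kruskal [BGK] did for steady states. We choose it so that Poisson's equation holds to high order (§3). We then remove the error exactly, and for all time, by solving a *linear* problem for the initial datum (§4). No nonlinear stability estimate along the echo chain is needed.

Echoes go back to [GOM], and echo chains to [MV, B]. Preparing data at a late time and solving backwards is used in [B], field-free backgrounds in [Z], and iteration of cascades over separated scales in [L].

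## 2. Preliminaries

Choose a Schwartz function $\psi\ge0$ with $\hat\psi\in C_c^\infty$, normalized so that $b=\psi*\langle v\rangle^{-N}$ has integral 1. Then $\hat b$ has compact support, and

$$
b\ge c\langle v\rangle^{-N},\qquad |b^{(j)}|\le C_j\langle v\rangle^{-N-j}.
$$

The function $b$ serves only to keep the data positive. Put $f^0=(1-\epsilon_0)\mu+\epsilon_0b$, with $\epsilon_0\in(0,1)$ so small that $\|f^0-\mu\|_s<\epsilon$.

Let $Y$ be the Fréchet space, with norms $\|\cdot\|_j$, of real smooth functions all of whose derivatives are $o(|v|^{-N})$. Define

$$
\mathcal X=\Big\{f^0+h:\ h\in Y,\ \iint h=0\Big\},\qquad
\mathcal U_0=\big\{f\in\mathcal X:\ \|f-\mu\|_s<\epsilon,\ \inf\langle v\rangle^Nf>0\big\}.
$$

Then $\mathcal X$ is a complete metric space, $\mathcal U_0$ is open, and $f^0\in\mathcal U_0\subset\mathcal B$.

We use the classical global well-posedness of (VP) in one dimension, in the following form. *The maps $f_{\rm in}\mapsto g(t)$ are homeomorphisms of $\mathcal X$, continuous locally uniformly in $t$.* The required bounds follow by induction on $j$ from

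$$
\|E\|_\infty\le C\|f_{\rm in}\|_{L^1},\qquad \|E\|_{C^{j+1}}\le C\|f\|_j,\qquad \tfrac d{dt}\|f\|_j\le C(1+\|E\|_{C^j})\|f\|_j .
$$

The same estimates control differences, and the equation is reversible. The space $\mathcal X$ is preserved because the characteristic flow changes $b$ by $O(\langle v\rangle^{-N-1})$, together with all derivatives. No sign condition is needed.

For a given field $E$, the transport equation in (VP) reads

$$
\partial_t\hat g=\mathcal L_E\hat g,\qquad (\mathcal L_Eu)(t,k,\xi)=-i(\xi-kt)\sum_lE_l(t)\,u(t,k-l,\xi-lt), \tag{1}
$$

and the density is $\rho_k(t)=\hat g(t,k,kt)$.

Call $G\in\mathcal X$ *silent from $T$* if $\hat G(k,kt)=0$ for all $k\ne0$ and $t\ge T$. The constant profile $G$ then solves (VP) on $[T,\infty)$ with $E=0$. Call $G$ *prepared* if

$$
G=\epsilon_0b+H\ \text{ with }\ \hat H\in C_c^\infty(\mathbb Z\times\mathbb R),\qquad G_{-1}(0)\neq0,\qquad D_{G_0}(1,0)\ne0 .
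$$

**Lemma 3.** *Let $T\ge1$. Every profile that is silent from $T-1$ is a limit in $\mathcal X$ of prepared profiles that are silent from $T$.*

*Proof.* Write the profile as $\epsilon_0b+H$ with $H\in Y$. Take a real Schwartz function $\chi$ with $\chi(0)=1$ and $\operatorname{supp}\hat\chi\subset[-1,1]$. Then $\chi(v/R)H$ is Schwartz and tends to $H$ in $Y$ as $R\to\infty$. The Fourier support grows by at most $1/R$ in $\xi$, so silence from $T$ holds.

Next apply a smooth even cutoff at high frequency, and restore the mass with a small multiple of $\psi$. To obtain $G_{-1}(0)\ne0$, add a small multiple of $\operatorname{Re}(e^{ix}w(v))$, where $0\le\hat w\in C_c^\infty((-2,-1))$ is nonzero. To obtain $D_{G_0}(1,0)\neq0$, add a small multiple of $\operatorname{Re}w(v)$. These operations preserve silence, and the last two preserve the mass. ∎

If $G$ is prepared, then $\hat G(q,\zeta)$ is continuous and supported in some set $|q|,|\zeta|\le K$. All the functions $(\zeta\partial_\zeta)^j\hat G$ are bounded, since $(\partial_vv)^jb\in L^1$.

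## 3. Choosing the field

In §§3–5 we fix a prepared profile $G$, silent from $T$, and an integer $p\ge3$. The parameter $\delta>0$ is sufficiently small, and

$$
\eta=\delta^{-p}.
$$

Constants never depend on $\delta$.

Let $\mathcal P$ be the set of families, indexed by small $\delta$, of real smooth functions $a(t,x)=\sum_{0<|k|\le L}a_k(t)e^{ikx}$ such that, for some constants $L$ and $C_d$:

* **(P1)** on the support of $a_k$ we have $\big||k|t-j\eta\big|\le L/\delta$ for some integer $1\le j\le L$;
* **(P2)** $\|\partial_t^da_k\|_{L^1}\le C_d\delta^d$ for all $d\ge0$.

Such an $a$ is supported in $\eta/(2L)\le t\le2L\eta$, and $|\partial_t^da_k|\le C_{d+1}\delta^{d+1}$. Given (P1), condition (P2) is equivalent to the bounds $\|(t\partial_t)^da_k\|_{L^1}\le C_d(\eta\delta)^d$.

The set $\mathcal P$ is a vector space. It is stable under $\partial_x$ and under multiplication by $\delta$ and by $(t/\eta)^{\pm1}$. A bounded shift in time changes an element of $\mathcal P$ by an element of $\delta\mathcal P$. For $k,l\geq 1$, the function $a_l(kt/l)$ satisfies the conditions required of a $k$th coefficient.

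Our field will be $E=(\delta/\eta)a$ with $a\in\mathcal P$. For $a^1,a^2,\dots\in\mathcal P$ define

$$
U_0=\hat G,\qquad U_n(t)=\int_0^t\mathcal L_{a^n/\eta}U_{n-1}\,d\tau,\qquad R_n(t,x)=\sum_{k\neq0}U_n(t,k,kt)e^{ikx}.
$$

These are multilinear in $a^1,\dots,a^n$. When all $a^j$ equal $a$, we write $U_n[a]$ and $R_n[a]$.

**Lemma 4.** *Let the $a^j$ be taken from a fixed finite subset of $\mathcal P$. The following hold for all $n\ge1$, with $C$ and $C_d$ independent of $n$ and $t$.*

*(a) $U_n(t)$ is supported where $|k|+|\xi|/\eta\le Cn$ and $\operatorname{dist}(\xi,\eta\mathbb Z)\le Cn/\delta$. Moreover,*

$$
\|U_n(t)\|_{L^1\cap L^\infty(\mathbb Z\times\mathbb R)}+\|(\eta/\xi)\,U_n(t,0,\xi)\|_{L^1_\xi}\le C^n .
$$

*(b) $R_n\in\mathcal P$, $R_n=0$ for $t\le\eta/C$, and $\|\partial_t^d(R_n)_k\|_\infty\le C_d^{\,n}$.*

*(c) $R_1[a]-Aa\in\delta\mathcal P$, where $Aa$ is the real mean-zero function with coefficients*

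$$
(Aa)_k(t)=-2\pi i\,\frac{kt}{\eta}\sum_{l>k}\frac{l-k}{l^2}\,G_{k-l}(0)\,a_l(kt/l),\qquad k\ge1 .
$$

*Proof.* Set $(k_n,\xi_n)=(k,\xi)$ and $(k_{j-1},\xi_{j-1})=(k_j-l_j,\xi_j-l_j\tau_j)$. Then

$$
U_n(t,k,\xi)=(-i)^n\sum_{l_1,\dots,l_n}\int_{0<\tau_1<\dots<\tau_n<t}\hat G(k_0,\xi_0)\prod_{j=1}^n\frac{\xi_j-k_j\tau_j}{\eta}\,a^j_{l_j}(\tau_j)\,d\tau. \tag{2}
$$

(a) On the support of the integrand, $|k_0|,|\xi_0|\le K$. Each $l_j\tau_j$ is $O(\eta)$ and lies within $L/\delta$ of $\eta\mathbb Z$. This gives the support statement, and shows that each fraction in (2) has modulus at most $Cn$.

The ordered integral of $\prod|a^j_{l_j}|$, summed over the $l_j$, is at most $C^n/n!$. Since $n^n/n!\le e^n$, the $L^1\cap L^\infty$ bound follows from the corresponding bound on $\hat G$. When $k=0$ the last fraction equals $\xi/\eta$, which gives the remaining bound.

(b) The function $R_n$ vanishes until the supports of the $a^j$ begin. Together with (a), this gives (P1).

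Put $\xi=kt$ and $\tau_j=t\theta_j$ in (2). The domain of integration becomes independent of $t$, while $\xi_0$ and each fraction become proportional to $t$. Hence $(t\partial_t)^d(R_n)_k$ is a sum of at most $(3n+1)^d$ expressions of the form (2). In each of them, $\hat G$ and $a^j$ are replaced by $(\zeta\partial_\zeta)^{d_0}\hat G$ and $(\tau\partial_\tau)^{d_j}a^j$, with $\sum d_j\le d$.

Return to the variables $\tau_j$, take absolute values, and integrate in $t$ first. Since $k\ne0$, the factor containing $\hat G$ has bounded $t$-integral. Arguing as in (a), we obtain

$$
\|(t\partial_t)^d(R_n)_k\|_{L^1}\le C_d^{\,n}(\eta\delta)^d.
$$

As $t\ge\eta/C$ on the support, this gives (P2) and the pointwise bounds.

(c) For $k\ge1$,

$$
(R_1[a])_k(t)=-i\sum_l\int_0^t\frac{k(t-\tau)}\eta\,a_l(\tau)\,\hat G(k-l,kt-l\tau)\,d\tau .
$$

If $l<k$, then $kt-l\tau\ge\tau>K$ on the support of $a_l$, so the term vanishes. If $l\ge k$, the substitution $\zeta=kt-l\tau$ turns the term into

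$$
-i\int\frac{k\big((l-k)t+\zeta\big)}{l^2\eta}\,a_l\Big(\frac{kt-\zeta}l\Big)\hat G(k-l,\zeta)\,d\zeta .
$$

For $l=k$ the integral is over $\zeta>0$, and it contributes an element of $\eta^{-1}\mathcal P$. For $l>k$ it is over all of $[-K,K]$. Setting $\zeta=0$ in the first two factors then makes an error in $\delta\mathcal P$. Finally, $\int\hat G(q,\zeta)d\zeta=2\pi G_q(0)$. ∎

The operator $A$ behaves like a backward shift: it annihilates the modes $\pm1$, and it is onto. We may therefore choose the first mode freely and cancel every error with higher modes.

Fix $0\le\varphi\in C_c^\infty((-1,1))$ with $\varphi(0)=\int\varphi=1$. Put

$$
\phi(t)=\delta\varphi(\delta(t-\eta)),\qquad a^0=2\phi(t)\cos x\in\mathcal P .
$$

**Lemma 5.** *For every $M\ge1$ there is $a\in a^0+\delta\mathcal P$ with $a_{\pm1}=\phi$ such that*

$$
F(a):=\sum_{n=1}^M\delta^{n-1}R_n[a]-\sigma\delta^p\partial_xa\ \in\ \delta^M\mathcal P .
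$$

*Proof.* Let $r\in\mathcal P$ have degree at most $L$. We solve $Aa'=r$ with $a'\in\mathcal P$ and $a'_{\pm1}=0$. Set $a'_l=0$ for $l>L+1$. For $k=L,L-1,\dots,1$ in turn, define

$$
a'_{k+1}\Big(\frac{kt}{k+1}\Big)=\frac{(k+1)^2}{G_{-1}(0)}\Big[\frac{i\eta}{2\pi kt}\,r_k(t)-\sum_{l>k+1}\frac{l-k}{l^2}G_{k-l}(0)\,a'_l(kt/l)\Big].
$$

The negative modes are the complex conjugates. The stability properties of $\mathcal P$ show that $a'\in\mathcal P$.

Since $Aa^0=0$, Lemma 4 gives $F(a^0)\in\delta\mathcal P$. Suppose $F(a)=\delta^jr$ with $j\ge1$ and $r\in\mathcal P$, and take $a'$ as above. By multilinearity and Lemma 4,

$$
F(a-\delta^ja')\in\delta^j(r-Aa')+\delta^{j+1}\mathcal P=\delta^{j+1}\mathcal P .
$$

Finitely many such steps prove the lemma. ∎

## 4. Exact control of the density by the initial datum

Let $a\in\mathcal P$, with constant $L$ in (P1), and let $E=(\delta/\eta)a$. Put $\bar T=3L\eta$, so that $E$ is compactly supported in $0<t<\bar T$. For $\kappa=(k,\xi)$ write

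$$
|\kappa|=|k|+|\xi|/\bar T.
$$

Set $c_N=N(2N+1)$. It is important that this exponent does not depend on $a$.

**Lemma 6.** *The following holds for small $\delta$. For $k\neq0$, let $r_k=\overline{r_{-k}}\in C^N([0,\infty))$ vanish for $t\le1$ and satisfy*

$$
|\partial_t^dr_k(t)|\le\varepsilon\, e^{-3|(k,kt)|}\qquad(d\le N).
$$

*Then $\partial_tu=\mathcal L_Eu$ has a solution on $t\ge0$, of class $C^N$, with $u(t,-\kappa)=\overline{u(t,\kappa)}$ and*

$$
u(t,k,kt)=r_k(t)\quad(k\ne0),\qquad u(\bar T,0,\cdot)=0,\qquad |\partial_\xi^du|\le C\varepsilon\,\eta^{c_N}e^{-|\kappa|}\quad(d\le N).
$$

*Proof.* We prescribe each frequency at its own time $t_*(\kappa)$. We then use a weight of Cauchy–Kovalevskaya type that absorbs the loss of a derivative on both sides of that time.

**Step 1: the weight.** Take $0\le\chi\in C_c^\infty$ equal to 1 on $[-L,L]$. Define a diffeomorphism $B:[0,\bar T]\to[0,1]$ by $B(0)=0$ and

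$$
B'(t)=c_\delta\Big(\frac1{\bar T}+\delta\sum_{1\le j,k\le L}\chi\big(\delta(t-j\eta/k)\big)\Big).
$$

The normalizing constant $c_\delta$ is bounded above and below. All derivatives of $B$ are bounded, $B'\ge c/\eta$, and

$$
\sum_l|E_l(t)|\le C\delta\,B'(t)/\bar T. \tag{3}
$$

For $\kappa\in\mathbb R^2$ define $t_*(0)=\bar T$ and

$$
t_*(\kappa)=\begin{cases}\min(\xi/k,\bar T),&k\xi>0,\\[4pt] B^{-1}\Big(\dfrac{|\xi|}{\bar T|\kappa|}\Big),&k\xi\le0,\ \kappa\neq0.\end{cases}
$$

This function is even and continuous away from the origin. It equals $\bar T$ when $k=0$.

For an integer $k\ne0$, it is smooth in $\xi$ except at $\xi=0$ and $\xi=k\bar T$, and elsewhere $|\partial_\xi^dt_*|\le C_d\eta^{2d}$ for $d\ge1$. At the two exceptional points $t_*\in\{0,\bar T\}$, and $E$ vanishes near these times. They therefore cause no loss of smoothness below.

For $0\le t\le\bar T$ set

$$
\Lambda(t,\kappa)=\Big|\int_{t_*(\kappa)}^t\frac{|\xi-k\tau|}{\bar T}\,B'(\tau)\,d\tau\Big| .
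$$

The factor $|\xi-k\tau|/\bar T$ is at most $|\kappa|$ and is 1-Lipschitz in $\kappa$. We claim that

$$
0\le\Lambda\le|\kappa|,\qquad|\Lambda(t,\kappa)-\Lambda(t,\kappa')|\le2|\kappa-\kappa'|. \tag{4}
$$

The first bound is clear. Since $\Lambda$ is continuous, it suffices to check the second in each open quadrant. Variation of the integrand contributes at most 1 to the Lipschitz constant.

If $k\xi>0$, the endpoint contributes nothing, because either it is constant or the integrand vanishes there. If $k\xi<0$, then $B(t_*)=|\xi|/(\bar T|\kappa|)$ has local Lipschitz constant at most $1/|\kappa|$, so the endpoint contributes at most 1. This proves (4).

**Step 2: contraction.** For $2\le\lambda\le3$ define

$$
\|u\|_{(\lambda)}=\sup_{[0,\bar T]\times\mathbb Z\times\mathbb R}e^{\lambda|\kappa|-\Lambda(t,\kappa)}|u(t,\kappa)|,\qquad (\mathcal Tu)(t,\kappa)=\int_{t_*(\kappa)}^t(\mathcal L_Eu)(\tau,\kappa)\,d\tau .
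$$

The shifts in (1) satisfy $|(l,l\tau)|\le2L$. By (4), they change the weight by a factor of at most $e^{10L}$.

Also, $\Lambda(\tau,\kappa)$ increases as $\tau$ moves away from $t_*$, at the rate $|\xi-k\tau|B'(\tau)/\bar T$. Hence (3) gives

$$
|\mathcal Tu(t,\kappa)|\le C\delta\|u\|_{(\lambda)}e^{-\lambda|\kappa|}\Big|\int_{t_*}^te^{\Lambda}\,\partial_\tau\Lambda\,d\tau\Big|\le C\delta\|u\|_{(\lambda)}e^{\Lambda(t,\kappa)-\lambda|\kappa|}.
$$

That is,

$$
\|\mathcal Tu\|_{(\lambda)}\le C\delta\|u\|_{(\lambda)}. \tag{5}
$$

**Step 3: derivatives.** For $0\le n\le N$ let $[u]_n=\max_{j+d=n}\|\partial_t^j\partial_\xi^du\|_{(3-n/N)}$. We claim that

$$
[\mathcal Tu]_n\le C\delta[u]_n+C\eta^{2N}\sum_{n'<n}[u]_{n'}. \tag{6}
$$

A derivative of $\mathcal L_Eu$ of order less than $n$ is a sum of shifted derivatives of $u$ of order less than $n$, with coefficients $O(1+|\kappa|)$. Lowering $\lambda$ by $1/N$ absorbs these coefficients. So its $\|\cdot\|_{(3-n/N)}$ norm is at most $C\sum_{n'<n}[u]_{n'}$. Since $\partial_t\mathcal Tu=\mathcal L_Eu$, this handles every derivative of $\mathcal Tu$ containing $\partial_t$.

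It remains to consider $\partial_\xi^n\mathcal Tu$, which has three kinds of terms.

* The term $\mathcal T\partial_\xi^nu$ is bounded by (5).
* The term $-in\int_{t_*}^t\sum_lE_l\,\partial_\xi^{n-1}u(\tau,k-l,\xi-l\tau)\,d\tau$ has norm at most $C[u]_{n-1}$, by (3) and the monotonicity of $\Lambda$.
* The endpoint terms are derivatives of $\mathcal L_Eu$ of order less than $n$, evaluated at $t_*$, where $\Lambda=0$. They are multiplied by products of derivatives of $t_*$ of total order at most $n$, and these products are $O(\eta^{2n})$.

This proves (6).

**Step 4: conclusion.** By (6), $\mathcal T$ has operator norm $O(\delta+\eta^{-1})$ on the Banach space of $C^N$ functions with norm $\sum_{n\le N}\eta^{-(2N+1)n}[u]_n$.

Let $\mathsf r(k,\xi)=r_k(\xi/k)$ if $k\xi>0$, and $\mathsf r=0$ otherwise. Then $[\mathsf r]_n\le\varepsilon$. The Neumann series gives a solution of $u=\mathsf r+\mathcal Tu$, and it preserves the conjugation symmetry. The stated bounds follow from $\Lambda\le|\kappa|$.

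Extend $u$ constantly for $t\ge\bar T$. The identity $u(t_*(\kappa),\kappa)=\mathsf r(\kappa)$ gives $u(\bar T,0,\cdot)=0$, and it gives $u(t,k,kt)=r_k(t)$ for all $t\ge0$. ∎

## 5. One layer

**Proposition 7.** *Let $G$ be prepared and silent from $T$. Let $p\ge3$ and $s'\in\mathbb N$. For all small $\delta$, with $\eta=\delta^{-p}$, there is a solution of (VP) on $[T,\infty)$ with $g(T)\in\mathcal X$ and the following properties.*

1. *$\|g(T)-G\|_{s'}+\sup_{t\ge T}\|g(t)-G\|_{L^2\cap L^\infty}\le C\delta$.*
2. *$E$ is supported in $\eta/C\le t\le C\eta$. Moreover, $t\|E(t)\|_\infty\le C\delta^2$ and $E_1(\eta)=\delta^2/\eta$.*
3. *The final spatial average $m$ satisfies $\|\hat m\|_{L^2(\xi\ge\eta/2)}\ge c\,\delta^{3/2}$.*
4. *$m$ is linearly unstable.*

*Proof.* Take $M=p(c_N+s'+1)$, take $a$ from Lemma 5, and put $E=(\delta/\eta)a$. This field satisfies property 2. The error in Poisson's equation is

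$$
r:=\sigma\partial_xE-\sum_{n\ge1}\delta^nR_n[a]=-\delta F(a)-\sum_{n>M}\delta^nR_n[a].
$$

By Lemma 4, $(R_n)_k$ is supported where $|(k,kt)|\le Cn$, and its derivatives up to order $N$ are at most $C^n$. So $r$ satisfies the hypothesis of Lemma 6 with $\varepsilon=C\delta^{M+1}$.

Let $u$ be the resulting solution, and define the real function $h$ by $\hat h=u(0)$. The bounds in Lemma 6 and the Riemann–Lebesgue lemma give $h\in Y$ and

$$
\|h\|_{s'}+\sup_t\|u(t)\|_{L^1\cap L^\infty}\le C\delta^{M+1}\eta^{c_N+s'+1}=C\delta .
$$

By (1), $u(t,0,0)$ is constant in time. It vanishes at $\bar T$, so $\iint h=0$.

Now set

$$
\hat g=\sum_{n\ge0}\delta^nU_n[a]+u .
$$

This function decays exponentially in $\kappa$ and solves (1). By $L^2$ uniqueness for the transport equation, $g$ is the profile obtained by transporting $G+h$ with the field $E$. In particular $g(T)=G+h$, since $E$ vanishes before time $\eta/C>T$.

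For $t\ge T$ and $k\ne0$, silence of $G$ gives

$$
\rho_k(t)=\sum_{n\ge1}\delta^n(R_n[a])_k(t)+r_k(t)=\sigma(\partial_xE)_k(t).
$$

Thus $g$ solves (VP) exactly on $[T,\infty)$. Property 1 follows from Lemma 4(a) and the bounds on $h$ and $u$.

**The final average.** Since $u(\bar T,0,\cdot)=0$, we have $\hat m=\sum_{n\ge0}\delta^nU_n[a](\bar T,0,\cdot)$. Let $c_*=-2\pi iG_{-1}(0)\ne0$. For $\xi\ge0$,

$$
U_1[a^0](\bar T,0,\xi)=-i\frac\xi\eta\int\phi(\xi-\zeta)\hat G(-1,\zeta)\,d\zeta=c_*\phi(\xi)+O_{L^1}(\delta).
$$

All terms here are supported in $|\xi-\eta|\le C/\delta$. Since $a-a^0\in\delta\mathcal P$, Lemma 4(a) gives, for $\xi\ge0$,

$$
\hat m(\xi)=\hat G(0,\xi)+c_*\delta\,\phi(\xi)+w(\xi),\qquad\int_0^\infty\Big(1+\frac\xi\eta\Big)|w|\,d\xi\le C\delta^2. \tag{7}
$$

Hence $\int_{|\xi-\eta|\le1/\delta}|\hat m|\ge c\delta$, and Cauchy–Schwarz gives property 3.

For a sufficiently large constant $C_1$ we also have

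$$
\int_0^{\eta-C_1/\delta}\xi\,|w|\,d\xi\le C\delta. \tag{8}
$$

To see this, first consider the contributions to $w$ of the $U_n$ with $n\le p$. On this interval they are supported in $\xi\le C/\delta$. By the last bound of Lemma 4(a), they contribute at most $C\delta^{-2}/\eta\le C\delta$. The terms with $n>p$ contribute at most $\eta\sum_{n>p}(C\delta)^n\le C\delta$.

**Instability.** Put $z=(\log(\eta\delta)+y)/\eta$, with $y$ in a compact subset of $\mathbb C$. For small $\delta$ we have $\operatorname{Re}z>0$. Moreover $z/\delta\to0$, and $|e^{-zt}|\le C/(\eta\delta)$ for $t\ge\eta-C_1/\delta$.

By (7) and (8), $w$ contributes $O(\delta)$ to $D_m(1,z)$. Also,

$$
\delta\int t\,\phi(t)e^{-zt}dt=\delta\eta\,e^{-z\eta}(1+o(1))=e^{-y}(1+o(1)).
$$

Therefore, as $\delta\to0$,

$$
D_m(1,z)\longrightarrow D_{G_0}(1,0)+\sigma c_*e^{-y}
$$

locally uniformly in $y$. Both constants are nonzero, so the limit is a nonconstant entire function with a zero. Hurwitz's theorem gives property 4. ∎

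## 6. Infinitely many layers: proof of Theorem 2

We construct open sets $\mathcal U_n\subset\mathcal X$, data $f^n\in\mathcal U_n$ and times $T_n\to\infty$ such that the field of $f^n$ vanishes for $t\ge T_n-1$. We start from $\mathcal U_0$, $f^0$ and $T_0=1$.

Suppose stage $n-1$ is complete. The image of $\mathcal U_{n-1}$ under $f_{\rm in}\mapsto g(T_{n-1})$ is open, and it contains a profile that is silent from $T_{n-1}-1$. By Lemma 3 it contains a prepared profile $G$ that is silent from $T_{n-1}$. It also contains a $\|\cdot\|_{s'}$-ball around $G$, for some $s'$.

Apply Proposition 7 with this $s'$ and with $p=3n$, and solve (VP) backwards from $T_{n-1}$. For small $\delta$ this yields a datum $f^n\in\mathcal U_{n-1}$. Put $t_n=\eta>T_{n-1}+1$, and choose $T_n>t_n$ so that the new field vanishes for $t\ge T_n-1$.

Note that $t_n^{-1/n}=\delta^3$. For $\delta$ small enough, the new solution therefore satisfies

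$$
\sup_{T_{n-1}\le t\le T_n}\Big(t\|E(t)\|_\infty+\|g(t)-g(T_{n-1})\|_{L^2\cap L^\infty}\Big)<\frac{2^{-n}}{T_{n-1}}, \tag{9}
$$

$$
|E_1(t_n)|>t_n^{-1-1/n},\qquad\|\hat g(T_n,0,\cdot)\|_{L^2(\xi\ge t_n/2)}>2t_n^{-1/n}. \tag{10}
$$

These are open conditions on the datum. Choose a neighbourhood $\mathcal U_n$ of $f^n$ on which they hold, with diameter at most $2^{-n}$ and closure contained in $\mathcal U_{n-1}$.

By completeness there is $f_{\rm in}\in\bigcap_n\mathcal U_n\subset\mathcal B$. Its solution satisfies (9) and (10) for every $n$. Part (a) follows at once.

By (9), $g(t)$ converges in $L^2\cap L^\infty$ to some $g_\infty$, with

$$
\|g_\infty-g(T_n)\|_{L^2}\le1/T_n\le t_n^{-1/n}.
$$

Plancherel's theorem and (10) give

$$
\|\hat g_\infty(0,\cdot)\|_{L^2(\xi\ge t_n/2)}\ge t_n^{-1/n}\qquad\text{for all }n.
$$

So the spatial average of $g_\infty$ is in no $H^\beta$ with $\beta>0$. If $\|g(t)\|_{H^\beta}$ stayed bounded along a sequence $t\to\infty$, weak compactness would give $g_\infty\in H^\beta$, a contradiction. This proves (b). ∎

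## 7. Delayed instability: proof of Theorem 1

Take $f_*=f^1$ from §6. Part (a) is contained in Proposition 7. For $t\ge T_1$ its profile is a fixed function

$$
G^*=m(v)+G^\sharp(x,v),
$$

where $m$ is unstable and $G^\sharp$ has zero spatial average.

We trigger the instability at an arbitrarily late time $\Theta$. The instability develops in time $O(\log\Theta)$, and over that interval $G^\sharp$ is too well mixed to interfere. All constants may now depend on $G^*$.

### Step 1: a seed with no past

Let $J_k(t)=\sigma t\hat m(kt)\mathbf 1_{t>0}$. These kernels are uniformly bounded and rapidly decreasing. For the linearization of (VP) at $m$ with datum $S$, the density solves

$$
\rho_k+J_k*\rho_k=\hat S(k,kt).
$$

We have $D_m(k,z)\to1$ as $|k|+|z|\to\infty$ in $\operatorname{Re}z\ge0$. So there is a zero $(k_0,z_0)$, with $k_0\ge1$, whose real part $\gamma=\operatorname{Re}z_0>0$ is maximal. Moreover, $|D_m|\ge c$ on $\operatorname{Re}z\ge3\gamma/2$.

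Let $0\le\chi\le1$ be smooth, equal to 0 for $t\le0$ and to 1 for $t\ge1$. Put

$$
\varrho(t)=\chi(t)e^{z_0t},\qquad\Sigma=\varrho+J_{k_0}*\varrho .
$$

Then $\Sigma=0$ for $t\le0$. Since $D_m(k_0,z_0)=0$, we also have $\Sigma=-(\varrho^-+J_{k_0}*\varrho^-)$ with $\varrho^-=(1-\chi)e^{z_0t}$. Hence $\Sigma$ is Schwartz.

Define $S=k_0\operatorname{Re}\big(e^{ik_0x}\Psi(v)\big)$, where $\hat\Psi(\xi)=\Sigma(\xi/k_0)$. Then $S$ is Schwartz and

$$
\hat S(k,kt)=0\qquad(t\le0). \tag{11}
$$

The linearized solution with datum $S$ has field $E^{\rm lin}=\sigma\operatorname{Im}\big(\varrho(t)e^{ik_0x}\big)$.

### Step 2: nonlinear growth near $m$

This is a bootstrap in the style of Guo and Strauss [GS]. Let $m+w$ solve (VP) with datum $m+\alpha S$, and let $\tilde E$ be its field. We claim that there is $c_1>0$, independent of $\alpha>0$, such that

$$
\|\tilde E(t)\|_{C^j}\le C_j\alpha e^{\gamma t},\qquad\|\tilde E(t)-\alpha E^{\rm lin}(t)\|_\infty\le\tfrac14\alpha e^{\gamma t}\qquad\text{while }\alpha e^{\gamma t}\le c_1. \tag{12}
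$$

Work on an initial time interval on which $\|\tilde E\|_\infty\le2\alpha e^{\gamma t}\le2$. The equation is

$$
\partial_tw+v\partial_xw+\tilde E\partial_vw=-\tilde Em' .
$$

Suppose inductively that $\|\tilde E\|_{C^j}\le C\alpha e^{\gamma t}$. Choose $\theta>0$ with $j\theta\le\gamma/2$, and let

$$
Q=\sum_{n+d\le j}\theta^d\|\langle v\rangle^N\partial_x^n\partial_v^dw\|_\infty .
$$

The commutators with $v\partial_x$ contribute at most $j\theta Q$. Integrating along characteristics gives

$$
Q(t)\le C\alpha+\int_0^t\Big[\big(\tfrac\gamma2+C\alpha e^{\gamma\tau}\big)Q(\tau)+C\alpha e^{\gamma\tau}\Big]d\tau .
$$

Gronwall's inequality gives $Q\le C\alpha e^{\gamma t}$, and hence $\|\tilde E\|_{C^{j+1}}\le C\alpha e^{\gamma t}$. This completes the induction.

Let $\rho'$ be the density of $w$ minus that of the linearized solution with datum $\alpha S$. Then $\rho'_k+J_k*\rho'_k=\Gamma_k$, where

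$$
\Gamma(t,x)=-\int_0^t\!\!\int(\tilde E\partial_vw)(\tau,x-(t-\tau)v,v)\,dv\,d\tau=O(\alpha^2e^{2\gamma t}).
$$

By the lower bound on $|D_m|$, causality, and Plancherel's theorem on the line $\operatorname{Re}z=3\gamma/2$,

$$
\int_0^te^{-3\gamma\tau}\|\rho'\|_{L^2}^2\,d\tau\le C\int_0^te^{-3\gamma\tau}\|\Gamma\|_{L^2}^2\,d\tau\le C\alpha^4e^{\gamma t}.
$$

The equation for $\rho'$ and Cauchy–Schwarz now give

$$
\|\rho'(t)\|_{L^2}\le\|\Gamma(t)\|_{L^2}+C\int_0^t\|\rho'\|_{L^2}\,d\tau\le C\alpha^2e^{2\gamma t}.
$$

So $\|\tilde E-\alpha E^{\rm lin}\|_\infty\le C\alpha^2e^{2\gamma t}$. For small $c_1$ this closes the bootstrap and proves (12).

### Step 3: the delayed data

Let $\mathcal U\subset\mathcal U_0$ be any open neighbourhood of $f_*$. Its image at time $T_1$ contains a $\|\cdot\|_{s''}$-ball around $G^*$, for some $s''$. For large $\Theta$ put $\alpha=\Theta^{-s''-1}$ and

$$
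g(T_1,x,v)=G^*(x,v)+\alpha S(x+\Theta v,v).
$$

The perturbation has $\|\cdot\|_{s''}$ norm $O(1/\Theta)$, so this profile comes from a datum in $\mathcal U$.

By (11) and the silence of $G^*$, the solution is free transport on $[T_1,\Theta]$. At time $\Theta$ the distribution is

$$
f^\Theta(x,v)=m(v)+\alpha S(x,v)+G^\sharp(x-\Theta v,v).
$$

Reset this time to zero. Define $t_\Theta$ by $\alpha e^{\gamma t_\Theta}=c_2$, where $c_2\le c_1$ is a small constant depending only on $G^*$. Then $t_\Theta=O(\log\Theta)$. We show that the true field $E$ satisfies

$$
\sup_{0\le t\le t_\Theta}\|E(t)-\tilde E(t)\|_\infty\longrightarrow0\qquad(\Theta\to\infty). \tag{13}
$$

### Step 4: the mixed part has negligible density

Transport $f^\Theta$ by the field $\tilde E$. The result is $\tilde f=m+w+f^\sharp$, where $f^\sharp$ is the transport of $G^\sharp(x-\Theta v,v)$.

Fix $t\le t_\Theta$. The characteristic through $(x,v)$ at time $t$ satisfies

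$$
X(\tau)=x-(t-\tau)v+\int_\tau^t(\tau'-\tau)\tilde E(\tau',X(\tau'))\,d\tau',\qquad V(\tau)=v-\int_\tau^t\tilde E(\tau',X(\tau'))\,d\tau'.
$$

By (12), $\|\tilde E(\tau)\|_{C^j}\le C_jc_2e^{-\gamma(t-\tau)}$. Differentiate in $v$ and estimate $\sup_\tau|\partial_v^jX|/(1+t-\tau)$ by induction on $j$. The top-order term has a coefficient $O(c_2)$ that does not depend on $j$, so it can be absorbed. For small $c_2$ and all $j\ge1$ we obtain

$$
|\partial_v^jX(\tau)|\le C_j(1+t-\tau),\qquad|\partial_v^jV|\le C_j,\qquad|\partial_vV-1|\le\tfrac12,\qquad|V-v|\le C .
$$

The density of $f^\sharp$ is

$$
\rho^\sharp(t,x)=\sum_{q\ne0}\int G^*_q(V(0))\,e^{-iq\Theta\Phi}\,dv,\qquad\Phi=V(0)-X(0)/\Theta .
$$

For large $\Theta$ we have $\partial_v\Phi\ge1/4$, and the $v$-derivatives of $\Phi$ of every positive order are bounded. Repeated integration by parts gives, for every $j$,

$$
\sup_{t\le t_\Theta}\|\rho^\sharp(t)\|_\infty\le C_j\Theta^{-j}. \tag{14}
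$$

### Step 5: comparison with the true solution

We use a one-dimensional weak–strong argument (compare [H]), which needs no derivatives of $f^\Theta$.

Let $(X,V)$ and $(\tilde X,\tilde V)$ now denote the forward flows of $E$ and $\tilde E$. Set

$$
\Delta(t)=\sup_{\mathbb T\times\mathbb R}\big(|X-\tilde X|+|V-\tilde V|\big).
$$

The field generated by a density $\rho$ is $\sigma W*\rho$, where $W$ is the periodic function equal to $\frac12-\frac x{2\pi}$ on $(0,2\pi)$. It satisfies

$$
|W(x-X)-W(x-\tilde X)|\le C\Delta+\mathbf 1_{\operatorname{dist}(x,\tilde X)\le\Delta}.
$$

Integrate this against $|f^\Theta|$. Since $|\tilde f|\le C\langle v\rangle^{-N}$, the fields generated by the true solution and by $\tilde f$ differ by at most $C\Delta$. The field generated by $\tilde f$ is $\tilde E+\sigma W*\rho^\sharp$. By (14),

$$
\|E-\tilde E\|_\infty\le C\Delta+C_j\Theta^{-j}.
$$

Since $\tilde E$ is uniformly Lipschitz,

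$$
\Delta(t)\le\int_0^t\big(C\Delta+C_j\Theta^{-j}\big)\,d\tau,
$$

with $C$ independent of $j$ and $\Theta$. Hence $\Delta\le C_j\Theta^{-j}e^{Ct_\Theta}$. As $t_\Theta=O(\log\Theta)$, taking $j$ large proves (13).

### Conclusion

For large $\Theta$, the function $\alpha E^{\rm lin}(t_\Theta)$ is a sinusoid of amplitude $c_2$. Returning to the original time, (12) and (13) give

$$
\|E(\Theta+t_\Theta)\|_{L^2}\ge\sqrt\pi\,c_2-\tfrac14\sqrt{2\pi}\,c_2-o(1)\ge c_2 .
$$

The function $\Theta\mapsto\Theta+t_\Theta$ is continuous and tends to infinity, so it takes every sufficiently large value. The constant $c_2$ does not depend on $\mathcal U$. This proves Theorem 1(b). ∎

## References

[B] J. Bedrossian, *Nonlinear echoes and Landau damping with insufficient regularity*, Tunisian J. Math. 3 (2021), 121–205.

[BCM] R. Bianchini, D. Córdoba, L. Martínez-Zoroa, *Non existence and strong ill-posedness in $H^2$ for the stable IPM equation*, arXiv preprint, October 2024.

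[BGK] I. Bernstein, J. Greene, M. Kruskal, *Exact nonlinear plasma oscillations*, Phys. Rev. 108 (1957).

[BMM] J. Bedrossian, N. Masmoudi, C. Mouhot, *Landau damping: paraproducts and Gevrey regularity*, Ann. PDE 2 (2016).

[GNR1] E. Grenier, T. Nguyen, I. Rodnianski, *Landau damping for analytic and Gevrey data*, arXiv:2004.05979.

[GNR2] E. Grenier, T. Nguyen, I. Rodnianski, *Plasma echoes near stable Penrose data*, arXiv:2004.05984.

[GOM] R. Gould, T. O'Neil, J. Malmberg, *Plasma wave echo*, Phys. Rev. Lett. 19 (1967).

[GS] Y. Guo, W. Strauss, *Nonlinear instability of double-humped equilibria*, Ann. Inst. H. Poincaré Anal. Non Linéaire 12 (1995).

[H] M. Hauray, *Mean field limit for the one dimensional Vlasov–Poisson equation*, Séminaire Laurent Schwartz (2012–2013).

[IPWW] A. Ionescu, B. Pausader, X. Wang, K. Widmayer, *Nonlinear Landau damping and wave operators in sharp Gevrey spaces*, arXiv preprint, 2024.

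[L] Y. Luo, *Infinitely many plasma echo cascades and Sobolev norm divergence at the Gevrey-3 threshold*, arXiv:2611.25540.

[LZ] Z. Lin, C. Zeng, *Small BGK waves and nonlinear Landau damping*, Comm. Math. Phys. 306 (2011).

[MV] C. Mouhot, C. Villani, *On Landau damping*, Acta Math. 207 (2011).

[Z] C. Zillinger, *On echo chains in Landau damping: traveling wave-like solutions and Gevrey 3 as a linear stability threshold*, Ann. PDE 7 (2021).

[ZZ] W. Zhao, R. Zi, *Stability of plasma echo growth and the sharp Sobolev stability threshold for the Vlasov–Poisson–Landau equation*, arXiv:2611.20080.
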